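# Hadwiger's theorem for definable functions and convex bodies on all isotropic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the continuous invariant valuations on definable functions, definable sets and convex bodies in every isotropic Riemannian space. For definable functions on ℝⁿ, this weakens the continuity hypothesis in the theorem of Baryshnikov, Ghrist and Wright, corrects its conclusion, and makes it an equivalence. For convex bodies, it extends the recent spherical and hyperbolic Hadwiger theorems to the complex, quaternionic and octonionic projective and hyperbolic spaces.

## 1. Introduction

### 1.1 Previous results

Hadwiger proved that the continuous motion invariant valuations on convex bodies in ℝⁿ are the linear combinations of the intrinsic volumes $\mu_0,\dots,\mu_n$. Alesker [A1] proved finite dimensionality when $SO(n)$ is replaced by any compact group transitive on the sphere.

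Baryshnikov, Ghrist and Wright [BGW] consider motion invariant valuations on definable functions on ℝⁿ that are continuous in a flat metric. Their main theorem states that these have the form $\sum_k\int c_k\circ h\,\lfloor d\mu_k\rfloor$, with $c_k$ continuous and monotone. Later Hadwiger theorems for functions treat other classes on ℝⁿ, such as quasi-concave [CL] and convex [CLM] functions.

In 2026 Knoerr [K1] extended Hadwiger's theorem to measurable valuations on polytopes. The spherical Hadwiger theorem was proved by Knoerr [K2], Wang and Wu [WW] and Lotz [L], and the hyperbolic one by Knoerr [K3].

The remaining isotropic spaces, such as $\mathbb{CP}^2$, have no totally geodesic hypersurfaces and hence no polytopes. There, to my knowledge, invariant valuations have been classified only when they are assumed in advance to be smooth or generalized in Alesker's sense [AB, BFS]. We derive smoothness from continuity.

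### 1.2 Setting

An *isotropic space* is a connected Riemannian manifold $M$ of dimension $n\ge2$ with a closed group $G$ of isometries acting transitively on the unit cotangent bundle $\pi:SM\to M$. By the Wang–Tits classification, $M$ is Euclidean or a rank one symmetric space. We use a semialgebraic model of $M$ in which all isometries are semialgebraic.

"Definable" means either semialgebraic throughout or globally subanalytic throughout. The additive (o-minimal) Euler characteristic is $\chi$. Forms and currents are twisted by the orientation bundle of $M$.

A bounded definable set $A$ has a normal cycle $\mathbf N(A)$ in $SM$ [Fu, N]. Let $\mathbf C(A)$ be its conormal cycle in the unit ball bundle: the zero section over $A$ plus the cone over $\mathbf N(A)$. Thus $\partial\mathbf C(A)=\mathbf N(A)$. Both are additive in $A$, and we extend additive set functions linearly to combinations of indicator functions. We write $\mathbf M$ for mass and $|\cdot|_\flat$ for the integral flat norm.

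Let $V$ be the finite-dimensional space of valuations
$$\mu(A)=a\operatorname{vol}(A)+\mathbf N(A)(\omega),\qquad a\in\mathbb R,\quad \omega\in\Omega^{n-1}(SM)^G.$$
These are the invariant smooth valuations [AB, BFS]. By Chern's Gauss–Bonnet formula, $\chi\in V$. For a real space form with its motion group, the intrinsic volumes are a basis of $V$. For complex projective or hyperbolic space of complex dimension $l$, $\dim V=\binom{l+2}{2}$. Fix a basis $\mu_0,\dots,\mu_m$ of $V$ with $\mu_m=\operatorname{vol}$.

Let $\mathrm{Def}(M)$ be the set of bounded definable functions with compact support. A *valuation* on it satisfies $v(0)=0$ and $v(f\vee g)+v(f\wedge g)=v(f)+v(g)$. Put
$$h^s=\mathbf 1_{\{h\ge s\}}\quad(s>0),\qquad h^s=-\mathbf 1_{\{h<s\}}\quad(s\le0).$$
The lower flat metric of [BGW] is
$$D(f,g)=\int_{\mathbb R}|\mathbf C(f^s)-\mathbf C(g^s)|_\flat\,ds .$$
We say that $h_j\to h$ *boundedly* if $D(h_j,h)\to0$, the $h_j$ are uniformly bounded and supported in one compact set, and $\sup_{j,s}\mathbf M(\mathbf C(h_j^s))<\infty$.

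### 1.3 Results

Let $(M,G)$ be any isotropic space.

**Theorem A (definable functions).**

(a) *A map $v:\mathrm{Def}(M)\to\mathbb R$ is a $G$-invariant valuation, continuous under bounded convergence, if and only if*
$$v(h)=\sum_{k<m}\int_{\mathbb R}c_k'(s)\,\mu_k(h^s)\,ds+\int_M c_m(h)\,d\mathrm{vol},\tag{1}$$
*where $c_0,\dots,c_{m-1}$ are locally absolutely continuous, $c_m$ is continuous, and all $c_k(0)=0$. The $c_k$ are unique.*

(b) *The valuation (1) is $D$-continuous if and only if $c_0,\dots,c_{m-1}$ are globally Lipschitz and, for some $C$ and all $t$,*
$$|c_m(t)|\le C|t|\ \ (M\text{ noncompact}),\qquad |c_m(t)|\le C(1+|t|)\ \ (M\text{ compact}).$$

The version for the upper flat metric follows by replacing $h$ by $-h$.

For nondecreasing $c_k$, a change of variable identifies the $k$-th term of (1) with $\int c_k\circ h\,\lfloor d\mu_k\rfloor$. The monotonicity asserted in [BGW] does not hold in general: $\int\sin h\,d\mathrm{vol}$ is $D$-continuous, and the coefficients are determined by $v(t\mathbf 1_A)=\sum_kc_k(t)\mu_k(A)$. Part (b) also shows that the hypothesis in (a) is strictly weaker than that of [BGW].

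Call an open metric ball *convex* if any two of its points are joined by exactly one geodesic inside it, and the squared distance from its centre is smooth on it with positive definite Hessian. A *convex body* is a compact geodesically convex subset of such a ball with nonempty interior.

**Theorem B (convex bodies).** *The Hausdorff continuous $G$-invariant valuations on convex bodies in $M$ are exactly the elements of $V$.*

This contains the Euclidean, spherical and hyperbolic Hadwiger theorems for convex bodies, and the proof does not use them. The theorems of [K1–K3] also cover valuations defined only on polytopes, which we do not treat.

Call a sequence of definable sets $A_j$ *null* if it lies in one compact set, $\mathbf M(\mathbf C(A_j))$ is bounded, and $|\mathbf C(A_j)|_\flat\to0$.

**Theorem C (definable sets).** *A $G$-invariant valuation on bounded definable sets that tends to $0$ along null sequences belongs to $V$.*

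All three results come from a theorem about domains. A *domain* is a set $A=\{f\le0\}$, where $f\in C^{1,1}(M)$, $0$ is a regular value, and $f-1$ has compact support. Domains converge *with bounded curvature* if they have defining functions $f_j$ converging uniformly to a defining function of the limit, with $f_j-1$ bounded in $C^{1,1}$ and supported in one compact set.

Let $\mathcal D$ be either (I) the class of all domains or (II) the class of domains that are convex bodies. Let $\mathcal D^\infty$ consist of the members with smooth boundary and, in case (II), positive definite second fundamental form.

**Theorem D (automatic smoothness).** *Let $v:\mathcal D\to\mathbb R$ be $G$-invariant and continuous under convergence with bounded curvature. Suppose that*
$$v(A\cup B)+v(A\cap B)=v(A)+v(B)\tag{2}$$
*whenever all four sets lie in $\mathcal D$ and $A\setminus B$, $B\setminus A$ have disjoint closures. Then there is $\mu\in V$ such that $v-\mu$ is constant along every smooth isotopy in $\mathcal D^\infty$.*

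**Method.** We write boundaries as graphs and mollify by translations and by adding polynomials. A spline expansion then produces a Lagrangian, and continuity forces its Euler–Lagrange expression to be of Monge–Ampère type.

Mollifying with a finite-dimensional group and then studying an invariant distribution is also the strategy of [K3]. Encoding a smooth valuation by a closed form, using Rumin's operator [R], is due to Bernig and Bröcker [BB]. The links between weak continuity, variational operators and minors go back to [BCO, AD].

## 2. Local functionals

Let $K\subset\mathbb R^d$ be a closed cube centred at $0$. A *local functional* is a real function $F$ on an open ball about $0$ in $C^{1,1}(K)$ such that:

- **(L1)** $F$ is continuous for uniform convergence within the ball.
- **(L2)** $F(u+\varphi+\psi)-F(u+\varphi)-F(u+\psi)+F(u)=0$ if $\varphi,\psi$ have disjoint supports and the four arguments lie in the ball.

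After shrinking the ball, $F$ is bounded and uniformly continuous for the uniform norm, by Arzelà–Ascoli. We apply $F$ to functions on $\mathbb R^d$ by restriction.

In this section, "small" means below a positive threshold depending only on $K$ and the radius of the ball. For smooth functions it refers to the $C^{6d}$ norm on a fixed large cube. Thresholds are lowered finitely many times.

Let $\mathcal P$ be the space of polynomials of degree at most two in each variable. For $\rho\in C_c^\infty(\mathbb R^d\times\mathcal P)$ supported in a small neighbourhood of $0$, put
$$F^\rho(u)=\int F\big((u+p)(\cdot-y)\big)\,\rho(y,p)\,dy\,dp .$$
This is a local functional on $2K$.

An *Euler operator* for $F$ is a smooth function $E(x,j)$ of $x$ and a finite-order jet $j$ near zero such that
$$\frac d{dt}F(u_t)=\int E(x,j_xu_t)\,\partial_tu_t\,dx$$
for smooth paths $u_t$ of smooth functions near zero. It is unique if it exists. In that case $F^\rho$ has the Euler operator
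$$E^\rho(x,j_xu)=\int E\big(x+y,\,j_x(u+p)\big)\,\rho(y,p)\,dy\,dp.\tag{3}$$

**Lemma 1.** *For every local functional $F$, the functional $F^\rho$ has an Euler operator of order at most $6d$, valid for all small smooth functions. It vanishes for $x\notin2K$ and is bounded by $C_\rho\sup|F|$.*

*Proof.* **Step 1: one knot.** Let $\mathcal S\supset\mathcal P$ be the $d$-fold tensor product of $\operatorname{span}\{1,t,t_+^2,t_-^2\}$. We claim that $F^\rho(\sigma(\cdot-x))$ is a smooth function of $x\in4K$ and small $\sigma\in\mathcal S$.

In one variable, let $\pi_+$ delete the $t_-^2$ term, let $\pi_-$ delete the $t_+^2$ term, and let $\pi_0$ delete both. For $\epsilon\in\{+,-,0\}^d$, put $\pi_\epsilon=\bigotimes_i\pi_{\epsilon_i}$, and let $z(\epsilon)$ be the number of zeros in $\epsilon$.

Identity (L2) also holds for small $\varphi,\psi$ supported in opposite closed half-spaces: translate $\psi$ slightly and use (L1). Applying this in each coordinate gives
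$$F(\sigma(\cdot-x))=\sum_\epsilon(-1)^{z(\epsilon)}F\big((\pi_\epsilon\sigma)(\cdot-x)\big).\tag{4}$$
Moreover $\pi_\epsilon\sigma=\pi_\epsilon\sigma_\epsilon$, where $\sigma_\epsilon\in\mathcal P$ is the piece of $\sigma$ on the orthant with signs $\epsilon$, reading $0$ as $+$.

Apply (4) to $\sigma+p(\cdot+x)$ at the point $x+y$. Substitute $y'=x+y$ and $p'=\sigma_\epsilon+p(\cdot+x)$, which has Jacobian $1$. We get
$$F^\rho(\sigma(\cdot-x))=\sum_\epsilon(-1)^{z(\epsilon)}\int F\big((\pi_\epsilon p')(\cdot-y')\big)\,\rho\big(y'-x,(p'-\sigma_\epsilon)(\cdot-x)\big)\,dy'dp'.$$
Here $(x,\sigma)$ occurs only inside $\rho$. This proves the claim and bounds each derivative by a constant times $\sup|F|$.

**Step 2: many knots.** Subtract a constant from $F^\rho$ so that $F^\rho(0)=0$. Let $s$ be a $C^1$ function supported in $4K$ that equals a small element of $\mathcal P$ on each cube of the grid $r\mathbb Z^d$. Near a vertex $x$, write $s=\sigma_x(\cdot-x)$ with $\sigma_x\in\mathcal S$.

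For $I\subset\{1,\dots,d\}$, obtain $\sigma^I$ from $\sigma$ by restricting to $\{x_i>0\text{ for }i\in I\}$ and extending polynomially in those variables. We claim that
$$F^\rho(s)=\sum_{x\in r\mathbb Z^d}\Theta(x,\sigma_x),\qquad \Theta(x,\sigma)=\sum_I(-1)^{|I|}F^\rho\big(\sigma^I(\cdot-x)\big).\tag{5}$$

Let $s_k$ be the extension, polynomial in $x_1$, of $s$ from the slab $kr\le x_1\le(k+1)r$. Write $a|b$ for the function equal to $a$ on $x_1\le kr$ and to $b$ on $x_1\ge kr$, and set $S_k=s|s_k$. The functions
$$S_{k-1}-s_{k-1}\qquad\text{and}\qquad S_k-S_{k-1}=(s_{k-1}|s_k)-s_{k-1}$$
have disjoint supports. By (L2),
$$F^\rho(S_k)-F^\rho(S_{k-1})=F^\rho(s_{k-1}|s_k)-F^\rho(s_{k-1}).$$
Summing gives $F^\rho(s)=\sum_k[F^\rho(s_{k-1}|s_k)-F^\rho(s_k)]$. Repeating this in the other coordinates proves (5). By Step 1, $\Theta$ is smooth. Also $\Theta(x,0)=0$.

**Step 3: the limit.** Let $u$ be small, smooth and supported in $3K$. Let $B$ be the tensor product quadratic B-spline supported on $[0,3]^d$, and put
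$$s^{(r)}=\sum_{a\in\mathbb Z^d}u(ra)\,B(\cdot/r-a).$$
Then $s^{(r)}\to u$ uniformly, with $C^{1,1}$ norm at most $C\|u\|_{C^2}$.

In one variable, the value, first derivative and right second derivative of $s^{(r)}$ at a knot $x$ are
$$\frac{u(x-r)+u(x-2r)}2,\qquad\frac{u(x-r)-u(x-2r)}r,\qquad\frac{u(x)-2u(x-r)+u(x-2r)}{r^2}.$$
The left second derivative is the last expression with $x$ replaced by $x-r$.

Taking tensor products, $\sigma_x=\sigma(x,r)$, where each coefficient of $\sigma(x,r)$ has the form $\int\partial^\beta u(x-ry)\,d\nu(y)$. Here all $\beta_i\le2$, and $\nu$ is a fixed compactly supported measure. So $\sigma(x,r)$ is small and is smooth in $(x,r)$, including at $r=0$.

Therefore $J(r)=\int\Theta(x,\sigma(x,r))\,dx$ is smooth near $0$. The integrand is smooth and compactly supported in $x$, uniformly in $r$. Poisson summation and (5) give
$$r^dF^\rho(s^{(r)})=J(r)+O(r^{d+1}).$$
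By (L1), $F^\rho(s^{(r)})\to F^\rho(u)$. Taylor's formula now forces
$$F^\rho(u)=\frac{J^{(d)}(0)}{d!}=\int L(x,j^{3d}_xu)\,dx,\qquad L=\frac1{d!}\,\partial_r^d\big|_{r=0}\Theta(x,\sigma(x,r)).$$

Take $E$ to be the Euler–Lagrange expression of $L$. Since $F^\rho(u)$ depends only on $u|_{2K}$, $E$ vanishes outside $2K$, and a cutoff removes the restriction on the support of $u$. The bound follows from Step 1. ∎

**Lemma 2.** *The Euler operator of $F^\rho$ has the form $E(x,u,\nabla u,\nabla^2u)$. It is a linear combination of the minors of $\nabla^2u$, including the constant $1$, with coefficients smooth in $(x,u,\nabla u)$.*

*Proof.* **Step 1: the order is at most two when $d=1$.** For $p\in\mathcal P$, let $T_xp$ be its tangent line at $x$. Gluing at $x$, put
$$\kappa(x,p)=F^\rho(p|T_xp)-F^\rho(T_xp).$$
This is smooth by Step 1 of Lemma 1. If $T_xp=T_xp'$, then (4) for $F^\rho$, applied to $p|p'$ and to $p'$, gives
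$$F^\rho(p|p')-F^\rho(p')=\kappa(x,p)-\kappa(x,p').$$
If $s$ equals $p_k$ on $[kr,(k+1)r]$, formula (5) therefore becomes
$$F^\rho(s)=\sum_k\big[\kappa((k+1)r,p_k)-\kappa(kr,p_k)\big]=\int\ell(x,s,s',s'')\,dx.$$
Here $\ell$ is $\partial_x\kappa$, expressed in terms of the 2-jet of $p$ at $x$. For smooth $u$, $(s^{(r)})''\to u''$ uniformly, so $F^\rho(u)=\int\ell(x,u,u',u'')\,dx$.

Apply (L1) to $u+\varepsilon\lambda^{-2}a(x)\cos\lambda x$ as $\lambda\to\infty$, where $a$ is a test function. It follows that
$$\int\!\!\int_0^{2\pi}\ell(x,u,u',u''-\varepsilon a\cos\theta)\,d\theta\,dx$$
is independent of small $\varepsilon$. Differentiating twice in $\varepsilon$ shows that $\ell$ is affine in $u''$. The Euler–Lagrange expression of $\ell_0(x,u,u')+\ell_1(x,u,u')u''$ has order at most two, because the terms in $u'''$ cancel.

**Step 2: the order is at most two for every $d$.** Let $\Lambda$ be the linearization of $E$ at a small smooth $u$. Suppose it has order $k\ge3$, with principal symbol $\lambda_k(x,\xi)$.

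Fix a unit vector $\xi$ and $a\in C_c^\infty(\mathbb R^d)$. Then
$$\Phi(f)=F^\rho\big(u+a(x)f(\xi\cdot x)\big)$$
is a local functional in one variable. It has the Euler operator
$$e(t,j_tf)=\int_{\xi\cdot x=t}a\,E\big(x,j_x(u+af(\xi\cdot x))\big)\,d\mathcal H^{d-1}.$$
Mollify $\Phi$ with an approximate identity. By (3), the resulting Euler operators converge smoothly to $e$ near the zero jet. By Step 1 they have order at most two, and hence so does $e$.

The coefficient of $f^{(k)}$ in the linearization of $e$ at $0$ is therefore zero:
$$\int_{\xi\cdot x=t}a^2\,\lambda_k(x,\xi)\,d\mathcal H^{d-1}=0 .$$
As $a,t,\xi$ are arbitrary, $\lambda_k=0$, a contradiction. Thus $E=E(x,z,q,S)$, where $(z,q,S)=(u,\nabla u,\nabla^2u)$.

**Step 3: minors.** Write $\Lambda=a^{ij}\partial_{ij}+b^i\partial_i+c$, with $a^{ij}=\partial E/\partial S_{ij}$ symmetric. A second variation is symmetric, so $\Lambda$ is formally self-adjoint. Hence $b^i=\sum_j\partial_ja^{ij}$, with total derivatives on the right.

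The left side contains no third derivatives of $u$, so those on the right cancel. Insert $u_{jkl}=\xi_j\xi_k\xi_l$ and contract with $\xi_i$. This gives
$$\partial_S^2E\,[\xi\xi^T,\xi\xi^T]=0 .$$
The matrices $\xi\xi^T$ span the symmetric matrices. Thus $E$ is separately affine in suitable linear coordinates, and so is a polynomial in $S$.

Its homogeneous part of degree $k$ satisfies the same identity. On $\sum_{i=1}^{k-1}t_i\xi_i\xi_i^T$ this part is multi-affine in $k-1$ variables and homogeneous of degree $k$, hence zero. So it vanishes on the symmetric matrices of rank less than $k$. Their ideal is generated by the $k\times k$ minors, by the second fundamental theorem for the orthogonal group [GoW, §12.2]. Therefore this part is a linear combination of those minors. ∎

On a contact manifold of dimension $2d+1$ with contact form $\alpha$, call a $(d+1)$-form $\Delta$ a *PC form* (Poincaré–Cartan form) if $d\Delta=0$ and $\alpha\wedge\Delta=0$. Then $\Delta=\alpha\wedge\theta$ and $\alpha\wedge d\alpha\wedge\theta=0$, so $\theta|_{\ker\alpha}$ is primitive. We use the following fact.

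**(P)** A primitive $d$-form on a $2d$-dimensional symplectic space is determined by its values on any nonempty open set of Lagrangian planes.

Indeed, a form vanishing on such a set vanishes on all Lagrangian planes, by analyticity. The primitive forms with this property form a proper submodule of an irreducible representation of the symplectic group.

Take $\alpha=dz-q\cdot dx$ on the space of 1-jets $(x,z,q)$. A path $u_t$, $0\le t\le1$, sweeps out the chain $\Sigma:(t,x)\mapsto j^1_xu_t$, and
$$\int_\Sigma\alpha\wedge\theta=\int_0^1\!\!\int\partial_tu_t\,(j^1u_t)^*\theta\;dt.\tag{6}$$

**Proposition 3.** *Let $F$ be a local functional. There are local functionals $F_j$ converging uniformly to $F$ on a ball in $C^{1,1}(2K)$, and PC forms $\Delta_j$ on a fixed neighbourhood of the zero section, such that:*

1. *$F_j(u_1)-F_j(u_0)=\int_\Sigma\Delta_j$ for every smooth path of small smooth functions;*
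2. *the $\Delta_j$ converge as distributions near the origin.*

*Proof.* Let $F_j=F^{\rho_j}$ for an approximate identity $\rho_j$, and let $E_j$ be its Euler operator. Uniform convergence follows from the uniform continuity of $F$.

Each minor of $\nabla^2u$, multiplied by $dx$, is the pullback under $j^1u$ of a constant $d$-form. By Lemma 2,
$$F_j(u)-F_j(0)=\int\!\!\int_0^1u\,E_j(x,t\,j^2_xu)\,dt\,dx=\int(j^1u)^*\omega_j$$
for a smooth $d$-form $\omega_j$ with compact support in $x$.

Wedging with $d\alpha$ is an isomorphism from $(d-1)$-forms to $(d+1)$-forms on $\ker\alpha$. As in [R], we can therefore choose $\beta_j$ so that $\Delta_j=d(\omega_j+\alpha\wedge\beta_j)$ is divisible by $\alpha$. Stokes' theorem gives assertion 1.

Next apply Lemma 1 and (3) to $F_j-F_k$, at $x=0$ and $u=0$:
$$\Big|\int(E_j-E_k)(y,j_0^2p)\,\rho(y,p)\,dy\,dp\Big|\le C_\rho\sup|F_j-F_k|\longrightarrow0 .$$
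The map $(y,p)\mapsto(y,j^2_0p)$ is a linear surjection onto the space of 2-jets. Every test function supported near the origin of that space is thus the pushforward of some $\rho$. Hence the $E_j$ converge as distributions near the origin.

Write $\Delta_j=\alpha\wedge\theta_j$. By (6), $(j^1u)^*\theta_j=E_j(x,j^2_xu)\,dx$. By (P), the coefficients of $\Delta_j$ at $(x,z,q)$ in the coframe $(\alpha,dx,dq)$ are fixed linear functionals of the polynomial $E_j(x,z,q,\cdot)$, which has degree at most $d$. Any such functional is integration against a test function supported near $S=0$. Assertion 2 follows. ∎

## 3. Proof of Theorem D

Put $d=n-1$. For $A\in\mathcal D^\infty$ and small $w\in C^{1,1}(\partial A)$, let $A_w$ be the domain bounded by the outward normal graph of $w$. It belongs to $\mathcal D$. In case (II) this holds because $A_w$ is connected, locally convex and contained in a convex ball.

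The functional $\hat F(w)=v(A_w)$ satisfies (L1). By (2), it satisfies (L2) for $\varphi,\psi\ge0$.

To remove the sign condition, note that the second difference in (L2) telescopes when either increment is written as a sum. So we may assume that $\varphi$ and $\psi$ are arbitrarily small multiples of fixed functions. Each is then a difference of small nonnegative functions, with the supports belonging to $\varphi$ disjoint from those belonging to $\psi$. Telescoping once more gives (L2).

**Step 1: local representation.** Fix $x\in\partial A$, with outer conormal $\xi\in SM$. We construct a PC form $\Delta$ near $\xi$ and a neighbourhood $U$ of $x$ in $\partial A$ such that
$$v(A_{w_1})-v(A_{w_0})=\int_\Sigma\Delta\tag{7}$$
for all smooth paths of $C^{6d}$-small smooth functions $w_t$ with $\partial_tw_t$ supported in $U$. Here $\Sigma$ is swept out by the conormals of $A_{w_t}$ over $U$.

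Choose coordinates on $\partial A$ centred at $x$. Together with the signed distance, they identify a neighbourhood of $\xi$, as a contact manifold, with a neighbourhood of the origin in the space of 1-jets. Let $\zeta$ be a cutoff equal to $1$ near $x$. Apply Proposition 3 to $F(u)=\hat F(\zeta u)$.

Take $U$ small and $g\in G$ near the identity. Then $gA_{w_t}=A_{w_t^g}$, where $w^g_t$ is small and $\partial_tw_t^g$ is supported in the interior of $\{\zeta=1\}$. Invariance and (L2) give
$$\hat F(w_1)-\hat F(w_0)=\hat F(w_1^g)-\hat F(w_0^g)=F(w_1^g)-F(w_0^g)=\lim_j\int_\Sigma g^*\Delta_j ,$$
uniformly in $g$. The last equality uses that the chain swept out by $w^g_t$ is $g\Sigma$, up to reparametrization and a stationary part.

Average over $g$ against a smooth probability density $\gamma$ supported near the identity. This gives
$$\hat F(w_1)-\hat F(w_0)=\lim_j\int_\Sigma\bar\Delta_j,\qquad\bar\Delta_j=\int_Gg^*\Delta_j\,\gamma(g)\,dg .$$

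For every $\eta\in SM$, the map $g\mapsto g\eta$ is a submersion. So for $\eta$ near $\xi$, each coefficient of $\bar\Delta_j(\eta)$ is the pairing of $\Delta_j$ with a test form supported near $\xi$ and depending smoothly on $\eta$. By Proposition 3 and Banach–Steinhaus, the $\bar\Delta_j$ converge in $C^\infty$ near $\xi$. They are PC forms, since $G$ preserves the contact structure. Their limit $\Delta$ satisfies (7), after shrinking $U$ and the bound on $w_t$.

**Step 2: the local forms agree.** By (6) and (P), the germ $\Delta^{A,x}$ at $\xi$ of a PC form satisfying (7) is unique. Functions $w_t$ supported near $x$ already determine it. In particular:

(i) If $A'$ is $C^{6d}$-close to $A$ and $x'\in\partial A'$ is close to $x$, then $\Delta^{A',x'}$ is a germ of the same form $\Delta$.

Now suppose that $A'\subset A$ are members of $\mathcal D^\infty$ that coincide near $x$. For small $w\le w'$ supported near $x$,
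$$A_w\cup A'_{w'}=A_{w'},\qquad A_w\cap A'_{w'}=A'_w,$$
and (2) applies. Two sufficiently small functions supported near $x$ have a small common upper bound. So $v(A_w)-v(A'_w)$ is independent of $w$. This proves:

(ii) For such $A'\subset A$, we have $\Delta^{A',x}=\Delta^{A,x}$.

Let $A^0,A^1\in\mathcal D^\infty$ have the same outer conormal $\xi$ at $x$. Choose local defining functions $f_0,f_1$ with the same differential at $x$. In case (II), make their Hessians positive definite by replacing $f_i$ by $f_i+\lambda f_i^2$ with $\lambda$ large.

For small $\varepsilon$, define $B^s$ as the zero sublevel set of a regularized maximum of
$$(1-s)f_0+sf_1\qquad\text{and}\qquad\operatorname{dist}(x,\cdot)^2-\varepsilon^2 .$$
A regularized maximum is smooth, convex, nondecreasing, at least the maximum, and equal to the maximum off a thin strip about the diagonal. Hence $B^s$ is a smooth path in $\mathcal D^\infty$ with conormal $\xi$ at $x$. For $i=0,1$, the domain $B^i$ lies in $A^i$ and coincides with it near $x$. By (i) and (ii), $\Delta^{A^0,x}=\Delta^{A^1,x}$.

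So the germ depends only on $\xi$. By (i), the germs define a global PC form $\Delta$ on $SM$. By uniqueness, it is $G$-invariant.

**Step 3: integration.** We show that
$$\Delta=a\,\pi^*\mathrm{vol}+d\omega\quad\text{with }\omega\text{ invariant}.$$
Split forms on $SM$ by horizontal degree, using the Levi-Civita connection. Let $p\ge1$ be the lowest horizontal degree occurring in $\Delta$. On the fibre over a point $o$, this component is a closed $(n-p)$-form on $S^{n-1}$ with values in $\Lambda^pT_o^*M$, twisted by orientation. It is invariant under the compact stabilizer $G_o$.

If $1<p<n$, this form is exact because $H^{n-p}(S^{n-1})=0$. If $p=1$, its integral is a $G_o$-invariant covector, hence zero, and it is again exact.

Average a primitive over $G_o$ and extend it to an invariant form on $SM$. Subtracting its differential, with the appropriate sign, raises $p$. When $p=n$, the remaining form is a multiple of $\pi^*\mathrm{vol}$, and the factor is constant by transitivity.

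Put $\mu=a\operatorname{vol}+\mathbf N(\cdot)(\omega)\in V$. By Stokes' theorem, $\mu$ also satisfies (7). Using a partition of unity, pass from $A$ to any sufficiently close smooth $A_w$ in finitely many steps, each supported in one of the sets $U$. This gives $(v-\mu)(A_w)=(v-\mu)(A)$, which proves the theorem. ∎

## 4. Proof of Theorem B

Convex bodies in a compact part of a convex ball have uniformly positive reach in coordinates. Indeed, the geodesic from $x$ to $y$ shows that $y-x$ lies within $C|x-y|^2$ of the tangent cone at $x$, and this is Federer's criterion [Fe, 4.18]. Normal cycles are additive, and they are continuous under Hausdorff convergence with uniformly positive reach [RZ]. So the elements of $V$ are continuous invariant valuations.

Conversely, let $v$ be a continuous invariant valuation. Take $\mu$ from Theorem D, case (II).

Let $K$ be a convex body, and let $q$ be the squared distance from the centre of a convex ball containing it. There are two cases.

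- If $M$ is noncompact, it is a Hadamard manifold and $\operatorname{dist}(\cdot,K)$ is convex. Put $f=\operatorname{dist}(\cdot,K)+\varepsilon q-\delta$.
- If $M$ is compact, it has positive curvature and $\operatorname{dist}(\cdot,\partial K)$ is concave on $K$ [CG, Theorem 1.10]. Put $f=-\operatorname{dist}(\cdot,\partial K)+\varepsilon q+\delta$ on the interior of $K$.

In both cases $f$ is a convex function plus a function with positive definite Hessian. By Greene and Wu [GrW], it can be approximated uniformly by smooth functions $\tilde f$ with positive definite Hessian. Letting $\varepsilon\ll\delta\to0$, we obtain bodies $\{\tilde f\le0\}\in\mathcal D^\infty$ converging to $K$.

Each of these is isotopic in $\mathcal D^\infty$ to a small ball. First shrink it through the sublevel sets of $\tilde f$ towards the minimum point $x_0$. Then interpolate linearly between $\tilde f-\tilde f(x_0)$ and $\operatorname{dist}(x_0,\cdot)^2$.

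Small balls are mutually isotopic. So $v-\mu$ takes a single value $c$ on all these bodies. By continuity, $v=\mu+c\chi$. ∎

## 5. Proof of Theorem C

We use two standard facts about normal cycles [Fu, N].

- **(N1)** In a definable family of subsets $A_s$ of a compact set, the masses $\mathbf M(\mathbf C(A_s))$ are bounded.
- **(N2)** Let $A$ and a one-parameter definable family $A_s$ lie in a compact part of a chart. If $\chi(A_s\cap H)\to\chi(A\cap H)$ as $s\to s_0$ for almost every closed half-space $H$, then $\mathbf C(A_s)\to\mathbf C(A)$ in flat norm.

The first follows from the uniform bounds on multiplicities and volumes in definable families. The second follows from Federer–Fleming compactness and Fu's uniqueness theorem [Fu, Theorem 3.2].

**Step 1: extension to all domains.** There are linear operators $T_j$ from compactly supported $C^{1,1}$ functions to definable $C^2$ functions with the following properties:

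- $T_j\varphi\to\varphi$ uniformly;
- $T_j\varphi$ is supported within distance $o(1)$ of the support of $\varphi$;
- $\|T_j\varphi\|_{C^2}\le C\|\varphi\|_{C^{1,1}}$ for supports in a given compact set.

To construct them, use a partition of unity and then cubic B-spline approximation with mesh $1/j$ in definable charts. For a defining function $f$, write $f^{(j)}=1+T_j(f-1)$.

Suppose that definable $C^2$ domains $A_j$ and $B_j$ both converge to $A=\{f\le0\}$ with bounded curvature. If $\varepsilon_j\to0$ slowly enough, then $Z_j=\{f^{(j)}\le\varepsilon_j\}$ contains $A_j\cup B_j$.

The normal cycles of $A_j$, $B_j$ and $Z_j$ have uniformly Lipschitz parametrizations by $\partial A$, converging uniformly to that of $\mathbf N(A)$. By the homotopy formula, $Z_j\setminus A_j$ and $Z_j\setminus B_j$ are null. Hence $v(A_j)-v(B_j)\to0$.

It follows that
$$\bar v(A)=\lim_j v(\{f^{(j)}\le0\})$$
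exists and can be computed from any such approximating sequence. So $\bar v$ is $G$-invariant and agrees with $v$ on definable $C^2$ domains. A diagonal argument, using the uniform bound on $T_j$, shows that $\bar v$ is continuous under convergence with bounded curvature.

For $A,B$ as in (2), cutoffs give defining functions $f$, $f+\varphi$, $f+\psi$, $f+\varphi+\psi$ of $A\cap B$, $A$, $B$, $A\cup B$, where $\varphi,\psi$ have disjoint supports. For large $j$, $T_j\varphi$ and $T_j\psi$ also have disjoint supports. The indicator functions of the four approximating sets then satisfy the corresponding additive identity pointwise. Thus $\bar v$ satisfies (2).

Take $\mu$ from Theorem D, case (I), and put $w=v-\mu$.

**Step 2: $w$ is a multiple of $\chi$.** Work in a definable chart whose image is a ball centred at $0$, with sets that are relatively compact in the chart. Let $0<t\le1$.

By Theorem D, $\bar v-\mu$ takes the same value on a smooth domain $A$ and on $tA$. By approximation, $w(tA)=w(A)$ for definable $C^2$ domains.

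A compact definable set $A$ is the zero set of a definable $C^2$ function $f\ge0$ [DM]. Restrict $f$ to a closed ball in the chart containing $A$ in its interior. For small $\varepsilon$, the set $\{f\le\varepsilon\}$ is then a $C^2$ domain.

For each half-space $H$, Hardt triviality and $\chi((0,\varepsilon])=0$ give $\chi(\{0<f\le\varepsilon\}\cap H)=0$ for small $\varepsilon$. By (N1) and (N2), the sets $\{0<f\le\varepsilon\}$ are null as $\varepsilon\to0$, and so are their dilates by $t$. Hence $w(tA)=w(A)$ for compact definable $A$. By linearity, this holds for all definable $A$.

If $\chi(A)=0$, then $tA$ is null as $t\to0$, again by (N1) and (N2). So $w(A)=0$.

Let $c$ be the value of $w$ on points, which is constant by invariance. The disjoint union of a point and an open segment has $\chi=0$, so $w=-c$ on open segments. Any $A$ can be given Euler characteristic zero by adding disjoint points or open segments. Therefore $w(A)=c\chi(A)$.

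Every bounded definable set is a finite disjoint union of sets lying in such charts. Hence $v=\mu+c\chi\in V$. ∎

## 6. Proof of Theorem A

For $\mu\in V$ and any integer combination $f$ of indicators of bounded definable sets,
$$\int_M|f|\,d\mathrm{vol}\le|\mathbf C(f)|_\flat,\qquad|\mu(f)|\le C_\mu|\mathbf C(f)|_\flat.\tag{8}$$
The first inequality follows by projecting to $M$.

For the second, extend $\omega$ to an invariant form $\tilde\omega$ on $T^*M$ supported near $SM$. Then $\mu(f)=\mathbf C(f)(a\,\pi^*\mathrm{vol}+d\tilde\omega)$, and this form is closed and bounded.

In particular, $\|f-g\|_{L^1}\le D(f,g)$ on $\mathrm{Def}(M)$.

**Sufficiency.** Formula (1) defines an invariant valuation, because $(f\vee g)^s+(f\wedge g)^s=f^s+g^s$.

Suppose that $D(h_j,h)\to0$. By (8), $\mu_k(h_j^s)\to\mu_k(h^s)$ in $L^1(ds)$, and $h_j\to h$ in $L^1(M)$.

If the convergence is bounded, all these functions have common bounds and common compact supports. Dominated convergence then gives $v(h_j)\to v(h)$.

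Under the conditions in (b), no such bounds are needed. The terms with $k<m$ converge because $c_k'\in L^\infty$. The last term converges by the growth condition and the generalized dominated convergence theorem.

For necessity, fix a definable chart whose image is a ball.

**Lemma 4.** *If $\mu\in V$ vanishes on all convex polytopes of dimension less than $n$ in the chart, then $\mu\in\mathbb R\operatorname{vol}$.*

*Proof.* Suppose that $\mu\ne0$. By Alesker's filtration theorem [A2], there is $k\le n$ such that
$$\mu_x(K)=\lim_{t\to0^+}t^{-k}\mu(x+tK)$$
defines a continuous, translation invariant, $k$-homogeneous valuation on each $T_xM$, independent of the chart and nonzero for some $x$. The same theorem says that $\mu$ is a smooth measure if $k=n$.

By invariance, each $\mu_x$ is nonzero and $G_x$-invariant. By hypothesis, it vanishes on lower-dimensional convex sets. The Klain–Schneider theorem [S] gives
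$$\mu_x(K)=a\operatorname{vol}(K)+\int f\,dS_{n-1}(K,\cdot)$$
with $f$ odd and continuous. Averaging over $G_x$ makes $f$ constant, hence zero. So $k=n$, and $\mu$ is an invariant smooth measure. ∎

Now let $v$ be an invariant valuation that is continuous under bounded convergence.

**Step 1: step functions.** By Theorem C, the valuation $c(t):A\mapsto v(t\mathbf 1_A)$ belongs to $V$. Write $c(t)=\sum_kc_k(t)\mu_k$. The $c_k$ vanish at $0$. They are continuous because $t_j\mathbf 1_A\to t\mathbf 1_A$ boundedly when $t_j\to t$. Any representation (1) has these coefficients, which proves uniqueness.

The valuation $v$ is additive on functions with disjoint nonzero sets. This is immediate for functions of the same sign, and $v(h)=v(h\vee0)+v(h\wedge0)$ gives the general case.

Let $h$ take its values in a finite set $t_0<\dots<t_l$ that includes $0$. Summation by parts gives
$$v(h)=\sum_ic(t_i)(\{h=t_i\})=\sum_{i\ge1}\big(c(t_i)-c(t_{i-1})\big)(h^{t_i}).\tag{9}$$

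**Step 2: test functions.** Let $Q$ be a convex polytope in a hyperplane of the chart, with unit normal $e$. Put
$$Q_\tau=Q+[0,\tau]e,\qquad Q^\circ_\tau=Q+[0,\tau)e .$$
By (N1) and (N2), $\mathbf C(Q_\tau)\to\mathbf C(Q)$ and $\mathbf C(Q_\tau^\circ)\to0$ as $\tau\to0$, with bounded masses. The same holds for their translates by fixed multiples of $\tau e$.

Given $0=b_0<a_1<b_1<\dots<a_r<b_r$, consider the nonnegative step function whose superlevel set at height $s$ is
$$Q^\circ_{(r+1-i)\tau}\ \text{ for }b_{i-1}<s\le a_i,\qquad Q_{(r-i)\tau}\ \text{ for }a_i<s\le b_i,$$
and is empty for $s>b_r$. These sets decrease with $s$, so the function exists.

Let $h_\tau$ be the sum of $l$ disjoint translates of this function, spaced by $(r+1)\tau e$. As $\tau\to0$, formula (9) and the definition of $D$ give
$$v(h_\tau)\to l\sum_i\big(c(b_i)-c(a_i)\big)(Q),\qquad\limsup D(h_\tau,0)\le\kappa\,l\sum_i(b_i-a_i).\tag{10}$$
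For small $\tau$ we also have $\mathbf M(\mathbf C(h_\tau^s))\le\kappa l$, and the supports lie in a fixed compact set. The constant $\kappa>0$ depends only on $Q$. Using $-h_\tau$ gives the same statements for $t\mapsto c(-t)$.

**Step 3: proof of (a).** Suppose that $t\mapsto c(t)(Q)$ is not absolutely continuous on $[0,T]$. Since it is continuous, there are systems of intervals as above whose total lengths tend to $0$ while the sums of increments stay away from $0$.

Take $l=1$, and choose $\tau$ sufficiently small for each system. By (10), we obtain functions converging boundedly to $0$ whose values under $v$ do not tend to $0$. This is a contradiction. The same argument applies on $[-T,0]$.

By Lemma 4, each $c_k$ with $k<m$ is a finite linear combination of the functions $c(\cdot)(Q)$. So it is locally absolutely continuous. Now (9) says that (1) holds for step functions.

For general $h$, put $h_j=\lfloor jh\rfloor/j$. Then $h_j^s=h^{\lceil js\rceil/j}$, and the masses are bounded by (N1).

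The map $s\mapsto\mathbf C(h^s)$ is flat continuous at almost every $s$. To see this, cut the support into finitely many definable pieces lying in charts. On each piece and for each half-space $H$, the function $s\mapsto\chi(h^s\mathbf 1_H)$ has finitely many jumps. Now apply Fubini's theorem and (N2).

By dominated convergence, $h_j\to h$ boundedly. Both sides of (1) pass to the limit. This proves (a).

**Step 4: proof of (b).** Suppose that $v$ is $D$-continuous. Choose $\delta>0$ so that $D(h,0)<\delta$ implies $|v(h)|\le1$.

Let $0<a<b$ with $b-a\le\delta/(2\kappa)$. Apply (10) with this one interval and $l=\lfloor\delta/(2\kappa(b-a))\rfloor$. We obtain
$$\big|(c(b)-c(a))(Q)\big|\le\frac1l\le\frac{4\kappa}\delta\,(b-a).$$
The same bound holds for negative arguments. By Lemma 4, $c_0,\dots,c_{m-1}$ are globally Lipschitz.

Their terms in (1) are therefore $D$-continuous. Hence $h\mapsto\int c_m(h)\,d\mathrm{vol}$ is $D$-continuous too, and is bounded by $1$ in absolute value near $h=0$.

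Let $R_\tau$ be the difference of two concentric closed coordinate balls of radii $r_0+\tau$ and $r_0$. By the homotopy formula $|\mathbf C(R_\tau)|_\flat\le C\tau$, while $\operatorname{vol}(R_\tau)\ge\tau/C$. Test on $t\mathbf 1_{R_\tau}$ with $\tau=\delta'/|t|$, where $\delta'$ is small and fixed. This gives $|c_m(t)|\le C'|t|$ for large $|t|$.

If $M$ is noncompact, also test on $t\mathbf 1_A$, where $A$ is a union of $\lfloor\delta'/|t|\rfloor$ disjoint $G$-translates of a fixed coordinate ball. This gives the same bound for small $|t|$. Continuity of $c_m$ covers the remaining values of $t$. ∎

*Remark.* Theorem A also holds on the real line. There Theorem C is elementary, since $v([a,b))$ is an additive function of $b-a$ that is continuous at $0$. Lemma 4 is immediate, and the rest of Section 6 is unchanged.
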